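# Planar graphs have polynomial planar slope number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every plane graph of maximum degree $\Delta$ has an embedding-preserving straight-line drawing with $\Delta^{O(1)}$ slopes. The best previous bound was $2^{O(\Delta)}$, and polynomial bounds were known only for special classes such as nested pseudotrees and planar partial 3-trees. Our drawings also have angular resolution $\Delta^{-O(1)}$, which improves the exponential bound of Malitz and Papakostas.

## 1. Introduction

The *planar slope number* $\operatorname{psn}(G)$ is the least number of edge slopes in a crossing-free straight-line drawing of $G$.

**Previous results.** Keszegh, Pach and Pálvölgyi [6] proved $\operatorname{psn}(G)\le 2^{O(\Delta)}$ for planar graphs of maximum degree $\Delta$, and gave examples that need $3\Delta-6$ slopes. To my knowledge this is still the best general upper bound; it is the one quoted in the 2026 paper [1].

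Jelínek et al. [5] obtained $O(\Delta^5)$ for planar partial 3-trees. Chaplick, Da Lozzo, Di Giacomo, Liotta and Montecchiani [3] obtained $O(\Delta^2)$ for nested pseudotrees, the first polynomial bound for a class of treewidth four. They asked whether 2-outerplanar graphs admit a subexponential bound.

The *angular resolution* of a drawing is the smallest angle between adjacent edges. Malitz and Papakostas [8] showed that $2^{-O(\Delta)}$ is always achievable and left open whether this is tight. Garg and Tamassia [4] found graphs that force $O(\sqrt{\log\Delta/\Delta^3})$.

**New result.** We remove all structural assumptions from the polynomial bounds.

> **Theorem.** There is an absolute constant $c$ such that every simple plane graph of maximum degree $\Delta\ge2$ has an embedding-preserving planar straight-line drawing in which
>
> 1. every edge is parallel to an integer vector $(a,b)$ with $|a|,|b|\le\Delta^c$;
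> 2. the lengths of any two adjacent edges differ by a factor of at most $\Delta^c$.
>
> In particular, every planar graph has planar slope number $\Delta^{O(1)}$ and angular resolution $\Delta^{-O(1)}$.

The angle bound follows from item 1, since the angle between two non-parallel integer vectors of length at most $N$ has sine at least $N^{-2}$. The exponent $c$ is large and we do not compute it, so the bounds of [3, 5] remain numerically better on their own classes. The proof is existential.

**Method.** Following [6, 8], we derive a drawing from a packing and round it to nested grids. The exponential loss in those papers arises because adjacent circles can have exponentially different radii.

We replace discs by sections $\{f\le\text{affine function}\}$ of a convex function $f$. The map $\nabla f$ turns a packing of sections into a straight-line drawing. This is a planar form of Schramm's midscribed polyhedra [9], and we prove the existence statement we need. Round sections of convex functions are also studied in [7].

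The new step is to let $f$ depend on its own packing. For each packing we build a convex function whose gradient magnifies the places where a large section has tiny neighbours (Section 6). A fixed-point argument (Section 3) gives a function that does this for its own packing. Adjacent vertices then have polynomially related sizes in the drawing (Section 5).

We use Brouwer degree and the Koebe–Andreev–Thurston theorem: every triangulation of the sphere is the contact graph of a circle packing, unique up to Möbius transformations and reflections.

## 2. Conventions and a class of convex functions

Until Section 7, $T$ is a simple plane triangulation with at least four vertices and maximum degree at most $D$. Put
$$\kappa=D^{-4},\qquad K=D^{10}.$$
We use parameters
$$D\ll M\ll P\ll R\ll Q\ll\Gamma,$$
each equal to its predecessor raised to a sufficiently large absolute power. Thus $\Gamma=D^{O(1)}$. Once these powers are fixed, we assume that $D$ exceeds a sufficiently large absolute constant.

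The notation $\operatorname{poly}(X)$ means a positive quantity at most $X^C$. Here $C$, like the constants in $O(\cdot)$ in Sections 2–6, is absolute and **independent of the chosen powers**.

Discs $B(x,t)$ are closed. Inequalities between symmetric matrices refer to the semidefinite order. Write
$$m_f(x,t)=\operatorname{diam}\nabla f(B(x,t)).$$
Let $\mathcal K$ be the set of $C^1$ functions $f:\mathbb R^2\to\mathbb R$ with $f(0)=0$, $\nabla f(0)=0$ and $\partial_1f(1,0)=1$, such that
$$\langle\nabla f(a)-\nabla f(b),a-b\rangle\ \ge\ \frac{|a-b|^3}{Mt^2}\,m_f(x,t)\qquad\text{whenever }a,b\in B(x,t).\tag{1}$$
It contains $f_0(x)=|x|^2/2$. Condition (1) implies
$$\operatorname{diam}\nabla f(X)\ \ge\ \frac{(\operatorname{diam}X)^2}{Mt^2}\,m_f(x,t)\qquad\text{for }X\subseteq B(x,t).\tag{2}$$

**Lemma 1.** *The set $\mathcal K$ is convex, and compact under locally uniform $C^1$ convergence. Its members are strictly convex and uniformly superlinear. Hence their gradients are homeomorphisms of $\mathbb R^2$.*

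*Proof.* The left side of (1) is linear in $f$ and the right side is convex in $f$. Both are continuous in $f$, so $\mathcal K$ is convex and closed. The normalization and (1) give $1\le m_f(0,t)\le Mt^2$ for $t\ge1$, and then strict convexity.

Choose $b,b'\in B(x,t)$ with $\nabla f(b)-\nabla f(b')=m_f(x,t)e$, where $|e|=1$. Applying (1) to $b+te$ and $b$ in $B(x,2t)$ gives
$$m_f(x,2t)\ge\langle\nabla f(b+te)-\nabla f(b'),e\rangle\ge m_f(x,t)+\frac{m_f(x,2t)}{4M}.$$
So the gradients are locally equicontinuous, which gives compactness. Also $m_f(0,t)\to\infty$ uniformly as $t\to\infty$. Superlinearity follows from $\langle\nabla f(a),a\rangle\ge|a|\,m_f(0,|a|)/M$. ∎

## 3. Packings and a fixed-point lemma

Place the outer vertices of $T$ at the corners of an equilateral triangle of side 2. Let $\Omega$ be the set of pairs $(p,d)$, where $p$ is a plane straight-line drawing of $T$ with this outer triangle and $d\in(0,\infty)^{V(T)}$. This is an open set of dimension $3|V(T)|-6=|E(T)|$.

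Given $f\in\mathcal K$ and $(p,d)\in\Omega$, define
$$g_v(x)=f(x)-\langle p_v,x\rangle+\text{constant},\qquad \min g_v=-d_v .$$
The minimum is attained at $c_v=(\nabla f)^{-1}(p_v)$. The *section* $S_v=\{g_v\le0\}$ is compact and strictly convex, with $C^1$ boundary and interior $\{g_v<0\}$.

Call $\pi=(f,p,d)$ a *packing* if, for every edge $uv$,
$$E_{uv}(f,p,d):=\min_x\max\{g_u(x),g_v(x)\}=0 .$$
This says that $S_u$ and $S_v$ meet in a single *contact point* $y_{uv}$. The functions $E_{uv}$ are continuous. Let $\mathcal Z$ be the set of all packings.

**Lemma 2.** *In a packing:*

*(a) The sections have pairwise disjoint interiors.*

*(b) The point $\nabla f(y_{uv})$ splits the edge $p_up_v$ into a segment in $\nabla f(S_u)$ and a segment in $\nabla f(S_v)$.*

*(c) If $w\neq u$, every connected set meeting both $\operatorname{int}S_u$ and $\operatorname{int}S_w$ meets the section of a neighbour of $u$.*

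*Proof.* (a) For $x\in\mathbb R^2$, let $G_x$ be the function on the outer triangle that is affine on each face and takes the value $g_v(x)$ at $p_v$. Any two of these functions differ by an affine function. For an inner edge $uv$, the function $G_{y_{uv}}$ vanishes on that edge and is nonnegative on both incident faces, so it is convex across the edge. Hence every $G_x$ is convex.

Suppose $g_u(x)<0$ and $g_w(x)<0$ with $u\ne w$. Then $G_x<0$ on the segment $p_up_w$. This segment meets the side opposite $u$ of some face at $u$. So $g_v(x)<0$ for a neighbour $v$ of $u$, contradicting $E_{uv}=0$.

(b) At $y=y_{uv}$, the vectors $\nabla f(y)-p_u$ and $\nabla f(y)-p_v$ are nonzero and point in opposite directions. So $\nabla f(y)$ lies on the edge. Suppose $\nabla g_u(x)=\theta\nabla g_u(y)$ with $0\le\theta<1$. Monotonicity gives $\langle\nabla g_u(y),y-x\rangle\ge0$. Hence $0=g_u(y)\ge g_u(x)+\langle\nabla g_u(x),y-x\rangle\ge g_u(x)$, so $x\in S_u$. The same argument applies to $v$.

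(c) Let $J_u$ be the preimage under $\nabla f$ of the cycle formed by the neighbours of $u$. By (b), this Jordan curve consists of one arc in each neighbour's section. If $w$ is not a neighbour of $u$, then $J_u$ separates $c_u$ from $c_w$ and avoids both interiors, so it separates the interiors. If $w$ is a neighbour, the claim is trivial. ∎

**Lemma 3.** *The set $\mathcal Z$ is compact.*

*Proof.* By Lemmas 1 and 2(b), the contact points are uniformly bounded, and hence so are the $d_v$. Thus every sequence of packings has a subsequential limit $(f,p,d)$ with $d\ge0$. In the limit, adjacent sections meet and the sets $\{g_v<0\}$ are pairwise disjoint.

Suppose some $d_v$ vanishes. Let $U$ be a component of the subgraph induced by such vertices. All sections of $U$ equal one point $x$, and $p_v=\nabla f(x)$ for $v\in U$. Each neighbour of $U$ outside $U$ has a section with $C^1$ boundary containing $x$, so there are at most two such neighbours.

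By 3-connectivity, $U$ omits at most two vertices of $T$. As $U$ contains at most one outer vertex, it contains one and omits the other two. Their sections touch at $x$, so $\nabla f(x)$ lies on the side joining them. But $\nabla f(x)$ is the third corner, a contradiction.

Thus $d>0$. Each $p_w$ lies in $\nabla f(\operatorname{int}S_w)$. By the proof of Lemma 2(b), each edge $p_up_v$ lies in $\nabla f(S_u\cup S_v)$. So no vertex lies on a non-incident edge. A limit of plane drawings with this property is a plane drawing, so the limit is a packing. ∎

**Lemma 4.** *Suppose each $\pi\in\mathcal Z$ is assigned a nonempty convex set $\mathcal F(\pi)\subseteq\mathcal K$, and the assignment has closed graph. Then some packing $\pi=(f,p,d)$ satisfies $f\in\mathcal F(\pi)$.*

*Proof.* First we show that $E(f_0,\cdot)$ has degree $\pm1$ on $\Omega$. For $f_0$, the sections are discs with centres $p_v$ and radii $\varrho_v=\sqrt{2d_v}$. By Lemma 2(a) and the Koebe–Andreev–Thurston theorem there is exactly one zero. Each $E_{uv}$ has the sign of $|p_u-p_v|-\varrho_u-\varrho_v$. By a linear homotopy, it suffices to show that these latter functions have nonsingular Jacobian at the zero.

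Let $(\dot p,\dot\varrho)$ be in the kernel. The outer edges force $\dot\varrho=0$ at the outer vertices. In a triangle formed by three tangent discs, the angle at one centre is invariant under scaling and has positive partial derivatives in the other two radii. The angle sum at an inner vertex $v$ is stationary, so $\dot\varrho_v/\varrho_v$ is a positively weighted average of the corresponding values at its neighbours. The maximum principle gives $\dot\varrho=0$. Rigidity of triangles then gives $\dot p=0$.

Next we use approximate selections, as in [2]. Cover $\mathcal Z$ by finitely many open balls of radius $\eta$ with centres $\pi_1,\dots,\pi_N$, and choose $F_j\in\mathcal F(\pi_j)$. A subordinate partition of unity is a map $\Theta$ from $\mathcal Z$ to the standard simplex in $\mathbb R^N$. Extend it continuously to $\mathcal K\times\Omega$, with values in the simplex.

Let $\theta\mapsto\bar\theta$ be a retraction of $\mathbb R^N$ onto the simplex. For $0\le s\le1$ put $f_{\theta,s}=(1-s)f_0+s\sum_j\bar\theta_jF_j$. The homotopy
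$$(\theta,p,d)\longmapsto\bigl(\theta-s\,\Theta(f_{\theta,s},p,d),\ E(f_{\theta,s},p,d)\bigr)$$
on $\mathbb R^N\times\Omega$ has compact zero set by Lemma 3, and has degree $\pm1$ at $s=0$. So it has a zero at $s=1$. This is a packing whose function is a convex combination of those $F_j$ for which $\pi_j$ is within $\eta$ of the packing.

Let $\eta\to0$ and pass to a limit packing $\pi=(f,p,d)$. By compactness and the closed graph, the functions $F_j$ in these combinations approach the closed convex set $\mathcal F(\pi)$ uniformly. Hence $f\in\mathcal F(\pi)$. ∎

## 4. Geometry of a packing

Fix a packing and write $m=m_f$. Each vertex has two sizes,
$$t_v=\operatorname{diam}S_v,\qquad r_v=\operatorname{diam}\nabla f(S_v).$$
The second is its size in the drawing. We have $|\nabla g_v|\le r_v$ on $S_v$. By (2),
$$r_v\le m(y,t_v)\le Mr_v\qquad(y\in S_v).\tag{3}$$

**Lemma 5.**

*(a) If $a,b\in S_v\cap B(x,t)$, then $S_v$ contains the disc with centre $(a+b)/2$ and radius $|a-b|^3m(x,t)/(12Mt^2r_v)$.*

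*(b) $S_v$ contains $B(c_v,t_v/(12M))$, and $|\nabla g_v|\ge r_v/(12M)$ outside $\operatorname{int}S_v$.*

*(c) Let $y\in\partial S_v\cap B(z,t)$ have outer unit normal $n$, and suppose $m(z,t)\le\varepsilon r_v/(12M)$. Then $\nabla g_v/|\nabla g_v(y)|$ is within $\varepsilon$ of $n$ on $B(z,t)$. A point $x$ of this disc lies in $\operatorname{int}S_v$ if $\langle x-y,n\rangle<-\varepsilon|x-y|$, and outside $S_v$ if $\langle x-y,n\rangle>\varepsilon|x-y|$.*

*Proof.* Integrating (1) over pairs of points symmetric about $(a+b)/2$ gives
$$g_v(a)+g_v(b)-2g_v\Bigl(\frac{a+b}2\Bigr)\ge\frac{|a-b|^3m(x,t)}{6Mt^2}.$$
With $|\nabla g_v|\le r_v$ this proves (a). A diametral pair gives $d_v\ge t_vr_v/(12M)$, and hence the inclusion in (b). Convexity along rays from $c_v$ gives $|\nabla g_v|\ge d_v/t_v$ outside $\operatorname{int}S_v$. Part (c) follows from (b) and integration along $yx$. ∎

**Lemma 6.** *If the sections of all neighbours of $u$, with at most one exception, lie in $B(z,t)$, then $r_u\le\operatorname{poly}(M)\,m(z,t)$.*

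*Proof.* Suppose $u$ is an inner vertex. Replace the arc of $J_u$ in the exceptional section, if there is one, by its chord. Since that section is convex, winding numbers about points of $\operatorname{int}S_u$ do not change. The new curve lies in $B(z,t)$. Hence $S_u\subseteq B(z,t)$ and $r_u\le m(z,t)$.

If $u$ is an outer vertex, the disc contains the section of another outer vertex. So it suffices to show that $1/(1000M)\le r_o\le24M$ for each outer vertex $o$. The upper bound follows from Lemmas 2(b) and 5(b).

Suppose $r_o<1/(1000M)$, and take $y\in S_o$. By (2), $\nabla f$ is within $1/10$ of $p_o$ on $B(y,10t_o)$. Let $e$ be the unit vector from $p_o$ towards the midpoint of the opposite side. For each other outer vertex $o'$,
$$g_{o'}(y+10t_oe)\le2.1\,t_o-10t_o(\sqrt3-0.1)<0 .$$
So these two sections overlap, a contradiction. ∎

**Lemma 7.** *If $B(z,t)$ meets three different sections $S_u,S_v,S_w$, then $\min(r_u,r_v)<P\,m(z,t)$.*

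*Proof.* Suppose not, and put $L=1000MD$. By (2),
$$m(z,Lt)\le ML^2m(z,t)\le\min(r_u,r_v)/(24ML).$$
Both $\partial S_u$ and $\partial S_v$ meet $B(z,t)$. Let $n_u,n_v$ be outer unit normals at such points. Apply Lemma 5(c) with $\varepsilon=1/(2L)$. Within $B(z,Lt)$, the half-plane $\langle x-z,n_u\rangle<-2t$ lies in $\operatorname{int}S_u$, and likewise for $v$.

Disjointness forces $|n_u+n_v|\le4/L$. So within $B(z,Lt)$, all other sections lie in a strip of width $8t$.

Consequently every other section that meets $B(z,Lt/2)$ has diameter less than $50Mt$. Otherwise, shrink it to diameter $50Mt$ about one of its points in that disc. By Lemma 5(b), the result contains a disc of radius greater than $4t$, yet it lies in the strip.

Take $x\in\operatorname{int}S_w\cap B(z,2t)$. The segment from $x$ to $x-5tn_u$ ends in $\operatorname{int}S_u$. It misses $S_v$, because $g_v$ increases along it. By Lemma 2(c), it meets the section of a neighbour of $u$ other than $v$.

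The neighbours of $u$ other than $v$ induce a connected graph. So all their sections lie in $B(z,7t+50MDt)\subseteq B(z,Lt/2)$. Lemma 6 now gives $r_u\le\operatorname{poly}(M)\,m(z,t)<P\,m(z,t)$, a contradiction. ∎

### Sites

For a vertex $u$ and a point $y$, define $s_u(y)$ by
$$m(y,s_u(y))=r_u/R.$$
This is well defined, since $m(y,\cdot)$ increases strictly and continuously from $0$ to $\infty$. Inclusion of discs shows that $s_u$ is 1-Lipschitz. By (3), $s_u(y)\le t_u$ for $y\in S_u$.

Call the contact point $y=y_{uv}$ a *site of $u$* if $t_v<s_u(y)/\Gamma^3$. At a site we write
$$s=s(y)=s_u(y),\qquad\sigma=s/\Gamma^3.$$
We let $n$ be the outer unit normal of $S_u$ at $y$. We use orthonormal *local coordinates* $(\xi,\zeta)$ centred at $y$, with the $\zeta$-axis in direction $n$.

Lemma 5(c) applies to $S_u$ on $B(y,s)$ with $\varepsilon=12M/R$. We call this *flatness*, and keep this value of $\varepsilon$ from now on.

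**Lemma 8.** *Let $y$ be a site of $u$, and let $0<d\le s/10$. There is $z\in\partial S_u$ with $d\le\xi(z)\le2d$ and $|\zeta(z)|\le3\varepsilon d$ such that $B(z,d/P^2)$ contains no contact point of the packing.*

*Proof.* Put $d'=d/(3D)$ and $d''=2d/P^2$. Choose $\xi(z)\in[d,2d]$ at distance at least $d'$ from the $\xi$-coordinates of all contact points of $u$. Flatness supplies $z$.

Suppose $B(z,d/P^2)$ contains a contact point. That point belongs to two sections other than $S_u$. By Lemma 2(c), some neighbour $v$ of $u$ has a point $a\in S_v\cap B(z,d'')$.

The segment $ay_{uv}\subseteq S_v$ stays within $d''$ of the segment $zy_{uv}\subseteq S_u$. Let $b$ be its point at distance $d'/2$ from $a$. Lemma 5(a), applied in $B(z,d')$, gives
$$\frac{d'\,m(z,d')}{96Mr_v}\le d''.$$
Hence $m(z,d'')\le r_v/P$. Also $m(z,d'')\le r_u/R$. The disc $B(z,d'')$ meets $S_u$, $S_v$ and a third section, contradicting Lemma 7. ∎

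## 5. Adapted functions

Put $\delta=\Gamma^{-5}$. Call $F\in\mathcal K$ *adapted* to a packing $\pi$ if the following holds at every site $y$ of every vertex $u$. Whenever $t>0$ and $z\notin S_u$ satisfy
$$e^{-1/\kappa}\sigma<t,\qquad e^{D^2}t<|z-y|<\sigma,\qquad|z-y_{uw}|>\tfrac12|z-y|\ \text{ for all neighbours }w\text{ of }u,\tag{4}$$
we have
$$\langle\nabla F(z)-\nabla F(y+tn),n\rangle\ \ge\ \delta\,m_F(y,s).\tag{5}$$

The functions adapted to $\pi$ form a convex set $\mathcal F(\pi)$. The sections, contact points, normals and the numbers $t_v,r_v,s$ vary continuously with $\pi$. Being a site, $z\notin S_u$, and (4) are open conditions, while (5) is closed. So $\mathcal F$ has closed graph.

**Proposition 9.** *Every packing has an adapted function.*

We prove this in Section 6. By Lemma 4, it yields a packing to which its own function is adapted.

**Proposition 10.** *If $f$ is adapted to the packing $(f,p,d)$, then $r_v\ge r_u/\Gamma^7$ for all adjacent $u,v$.*

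*Proof.* Let $y=y_{uv}$ and $s=s_u(y)$. If $y$ is not a site of $u$, then $S_v\cap B(y,s)$ has diameter at least $s/(2\Gamma^3)$. By (2), $r_v\ge r_u/(4MR\Gamma^6)$, which suffices.

Now let $y$ be a site of $u$. Put
$$W=e^{4D^2},\qquad\tau_0=\sigma W^{-2D-1},\qquad\bar m=m(y,s)=r_u/R .$$
Note that $\tau_0/W>e^{-1/\kappa}\sigma$. If $t_v\ge\tau_0$, apply (5) with $z=y+\tau_0n$ and $t=\tau_0/W$. The required conditions hold by flatness. We get $m(y,t_v)\ge\delta\bar m$, and (3) finishes the proof.

It remains to rule out $t_v<\tau_0$. We do so by finding two overlapping sections.

Consider the at most $2D$ numbers $t_w$ and $|y_{uw}-y|$, where $w$ is a neighbour of $u$. For some $\tau=\tau_0W^i$ with $0\le i\le2D$, none of them lies in $(\tau,W\tau)$. Call $w$ *large* if $t_w\ge W\tau$. The vertex $v$ is not large.

If at most one neighbour were large, the sections of all the others would lie in $B(y,D\tau)$. Lemma 6 would give $r_u\le\operatorname{poly}(M)r_u/R$, which is false. So, walking around $u$ from $v$ in both directions, we find two distinct large neighbours whose sections meet $B(y,D\tau)$.

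Let $w$ be either of them, let $g=g_w$, and take $q\in S_w\cap B(y,D\tau)$. Put $t=e^{2D^2}\tau$. We show that $g(y+tn)<0$, which contradicts Lemma 2(a).

Let $z$ minimize $g$ on the square $|\xi|,|\zeta|\le W\tau/4$. Then $g(z)<0$, so $z\notin S_u$. By flatness $z$ is not on the bottom side, and therefore $\partial_\zeta g(z)\le0$.

Either $z$ is on the boundary of the square or $z=c_w$. Using Lemma 5(b) in the second case, we get
$$W\tau/(12M)\le|z-y|\le W\tau/2 .$$
By the choice of $\tau$, the pair $(t,z)$ satisfies (4). Write $\nabla g(y+tn)=(a,-b)$ in local coordinates. Then (5) gives $b\ge\delta\bar m$.

The points $q+t(\pm1,-1)$ lie in $S_u$, so $g\ge0$ at both, whereas $g(q)\le0$. Since $\nabla g$ is within $\bar m$ of $(a,-b)$ on $B(y,s)$, it follows that $|a|\le b+2\bar m$. Thus $|\nabla g|\le2b+3\bar m\le5b/\delta$ on that disc, and $g(y)\le5D\tau b/\delta$. By convexity,
$$g(y+tn)\le g(y)-bt\le b\tau\bigl(5D\Gamma^5-e^{2D^2}\bigr)<0 .\qquad∎$$

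## 6. Proof of Proposition 9

Fix a packing. Starting from $f_0$, we add a compactly supported function at each site, going from large scales to small ones. The supports may be nested arbitrarily deeply, so we must prevent distortion from accumulating.

For a positive definite matrix $H$, put
$$\Phi(H)=K\lambda_{\min}(H)-\lambda_{\max}(H).$$
This function is concave, positively homogeneous and $(K+1)$-Lipschitz. The inequality $\Phi(H)\ge0$ says that $H$ has condition number at most $K$. We will keep this inequality for the Hessian wherever a later modification takes place.

### 6.1 A model function

**Lemma 11.** *There is a $C^1$ function $\psi$ on $\mathbb R^2$, smooth off the origin and positively homogeneous of degree $1+\kappa$, such that for $x=(\xi,\zeta)\ne0$:*

*(a) $D^{-5}|x|^{\kappa-1}I\le\nabla^2\psi(x)\le D^5|x|^{\kappa-1}I$;*

*(b) $|\nabla\psi(x)|=O(|x|^\kappa)$ and $\|\nabla^3\psi(x)\|\le\operatorname{poly}(D)|x|^{\kappa-2}$;*

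*(c) $\partial_\zeta\psi(x)=(1+O(\kappa))|x|^\kappa$ if $\zeta\ge-|x|/10$.*

*Proof.* Start with the convex function $\max(\zeta+\xi,\zeta-\xi,-\zeta)$, which is comparable to $|x|$. Average it over rotations by angles in $[-\kappa,\kappa]$, using a standard smooth mollifier, and add $\kappa|x|$. Call the result $N$, and put $\psi=N^{1+\kappa}$.

On the unit circle, $N$ is comparable to 1 and equals its own radial derivative. There we also have $|\nabla N|=O(1)$ and $\|\nabla^3N\|=O(\kappa^{-2})$. Moreover $\nabla^2N=\alpha\,e\otimes e$, where $e$ is the unit tangent and $\kappa\le\alpha\le O(1/\kappa)$. Therefore
$$\nabla^2\psi=(1+\kappa)\bigl(N^\kappa\nabla^2N+\kappa N^{\kappa-1}\nabla N\otimes\nabla N\bigr)$$
has eigenvalues between a constant times $\kappa$ and $O(1/\kappa)$ on the unit circle. This gives (a) and (b).

The initial function has $\zeta$-derivative 1 where $\zeta>-|\xi|/2$. So $\partial_\zeta N=1+O(\kappa)$ in the sector of (c), which proves (c). ∎

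### 6.2 Clusters of sites

Join two sites $y,y'$ of the same vertex if $|y-y'|\le\max(s(y),s(y'))/(10D)$. Call the resulting components *clusters*. A cluster has at most $D$ sites. Since $s_u$ is 1-Lipschitz, $s$ varies by a factor of at most 2 on a cluster.

List the clusters of all vertices as $Y_1,Y_2,\dots$, in non-increasing order of
$$\rho_k=\Gamma^{-2}\min_{y\in Y_k}s(y).$$
Let $u_k$ be the vertex to which $Y_k$ belongs. Define the *zone*
$$Z_k=\bigcup_{y\in Y_k}B(y,R\rho_k).$$
For $y\in Y_k$, apply Lemma 8 with $d=R\rho_k/10$ to get a point $z_y$. Define the *exceptional set*
$$X_y=B(y,R\rho_k)\cap\bigl(S_{u_k}\cup B(z_y,d/(2P^2))\bigr).$$

**Lemma 12.** *Let $j<k$.*

*(a) $\operatorname{dist}(Y_j,Y_k)>\Gamma\rho_k$.*

*(b) If $x\in Z_j$ and $\operatorname{dist}(x,Y_k)\le10Q\rho_k$, then $\operatorname{dist}(x,Y_j)\ge\Gamma\rho_k/2$ and $\rho_j\ge4\rho_k$.*

*(c) $Z_k$ is disjoint from $X_{y'}$ for all $y'\in Y_j$.*

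*Proof.* Let $y=y_{u_kv}\in Y_k$. We claim that
$$\operatorname{dist}(y,Y_j)\le\Gamma\rho_j\quad\Longrightarrow\quad\operatorname{dist}(y,S_{u_j})>\Gamma\rho_k.\tag{6}$$
Take $y'\in Y_j$ with $|y-y'|\le\Gamma\rho_j$. Then $u_j\ne u_k$, since otherwise $y$ and $y'$ would be joined. Also $u_j\ne v$, since $t_v<2\rho_k/\Gamma<s(y')\le t_{u_j}$.

The disc $B(y,\Gamma\rho_k)$ lies in both $B(y,s(y))$ and $B(y',s(y'))$. So $m(y,\Gamma\rho_k)\le\min(r_{u_j},r_{u_k})/R$. This disc meets $S_{u_k}$ and $S_v$, so by Lemma 7 it misses $S_{u_j}$. This proves (6). Part (a) follows, and (b) follows from (a).

For (c), suppose $B(y,R\rho_k)$ meets $X_{y'}$. Then (6) applies. Hence this disc misses $S_{u_j}$, and its radius is less than $|y-z_{y'}|/2$. Since $y$ is a contact point, $|y-z_{y'}|>d/P^2$, where $d=R\rho_j/10$. So the disc also misses $B(z_{y'},d/(2P^2))$, a contradiction. ∎

### 6.3 The modification at one site

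For $y\in Y_k$, put $\rho=\rho_k$ and, in local coordinates at $y$,
$$\psi_y=\rho^2\psi(\xi/\rho,\zeta/\rho),\qquad\omega_y(x)=(|x-y|/\rho)^{\kappa-1}.$$
Thus $D^{-5}\omega_yI\le\nabla^2\psi_y\le D^5\omega_yI$, and $\Phi(\nabla^2\psi_y)\ge0$.

Cutting off $\psi_y$ causes a small error. The next lemma first creates room for this error, at a cost paid only in the exceptional set.

**Lemma 13.** *Let $H$ be a field of positive definite matrices on $B(y,R\rho)$, and put $\lambda=\|H(y)\|$. Suppose that $\Phi(H)\ge0$ and $\|H-H(y)\|\le\lambda/Q$ on this disc. Then there is a $C^1$ function $h_y$, of class $C^3$ off $y$ and supported in $B(y,R\rho)$, such that off $y$:*

*(i) $\bigl\|\nabla^2h_y-\lambda\mathbf 1_{B(y,\sqrt R\rho)}\nabla^2\psi_y\bigr\|\le\lambda/(4K)$;*

*(ii) $|\nabla h_y|\le\operatorname{poly}(R)\lambda\rho$ and $\|\nabla^3h_y(x)\|\le\operatorname{poly}(R)\lambda\,\omega_y(x)/|x-y|$;*

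*(iii) $\Phi(H+\nabla^2h_y)\ge0$ on $B(y,R\rho)\setminus X_y$.*

*Proof.* The statement is invariant under scaling. So assume $\lambda=1$ and $\xi(z_y)=1$, which gives $5\le R\rho\le10$. Put $\gamma=P^{-3}$ and consider the box $[-3,2]\times[-2,2]\subset B(y,R\rho)$. By flatness and Lemma 8, the set $X_y$ contains

- the part of the box where $\zeta\le-\gamma/10$, and
- the square $|\xi-1|\le\gamma$, $|\zeta|\le\gamma$.

*Step 1: a function whose Hessian has rank at most one outside $X_y$.* For $\theta\in[\gamma/8,\gamma/4]$, put
$$L=\theta(1+\xi)-\zeta,\qquad a=\nabla L=(\theta,-1),\qquad\varphi=\beta\,L_+^4 .$$
Here $L_+=\max(L,0)$, and $\beta$ is a smooth cutoff. It equals 1 on $[-2,1-\gamma/2]\times[-1,1]$ and is supported in $[-3,1+\gamma/2]\times[-2,2]$. Its derivatives up to order three are bounded by $\operatorname{poly}(P)$.

Consider a point of the box outside $X_y$ at which $L>0$. It satisfies $-\gamma/10<\zeta<\gamma$, and hence $\xi>-2$ and $|\xi-1|>\gamma$. So $\beta$ is locally constant there, equal to 0 or 1. Therefore
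$$\nabla^2\varphi=12\beta L_+^2\,a\otimes a\quad\text{outside }X_y.\tag{7}$$
Formula (7) also holds on $B(y,\gamma/100)$, where $\beta=1$ and $L\ge\gamma/10$.

*Step 2: creating room.* We choose $\theta$ and $\mu\in[-1,1]$ so that $\|\mu\nabla^2\varphi\|\le\gamma^3/2$ and $H'=H+\mu\nabla^2\varphi$ satisfies
$$\Phi(H')\ge0\ \text{ outside }X_y,\qquad\Phi(H')\ge1/\operatorname{poly}(P)\ \text{ on }B(y,\gamma/100).\tag{8}$$
If $\Phi(H(y))\ge1/2$, take $\mu=0$.

Otherwise the eigenvalues of $H(y)$ are 1 and a number below $3/(2K)$. Then $\Phi$ is smooth near $H(y)$. Its derivative at $H(y)$ in direction $a\otimes a$ is
$$q(\theta)=K\langle a,e_{\min}\rangle^2-\langle a,e_{\max}\rangle^2,$$
where $e_{\min},e_{\max}$ are unit eigenvectors.

The polynomial $q$ has degree at most two and has a coefficient of absolute value at least $K/2$. By interpolation at three points, some $\theta\in[\gamma/8,\gamma/4]$ satisfies $|q(\theta)|\ge c_0\gamma^2$, with $c_0>0$ absolute. At matrices within $\gamma^3$ of $H(y)$, the same directional derivative differs from $q(\theta)$ by $O(K\gamma^3)\le c_0\gamma^2/2$.

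Give $\mu$ the sign of $q(\theta)$, and take $|\mu|=P^{-C}$ with $C$ absolute and large enough that $\|\mu\nabla^2\varphi\|\le\gamma^3/2$. Wherever (7) holds, we obtain
$$\Phi(H')\ge\Phi(H)+6c_0\gamma^2|\mu|\beta L_+^2 .$$
This proves (8).

*Step 3: inserting the model.* Let $\chi$ be a standard radial cutoff that equals 1 on $B(y,\sqrt R\rho)$ and is supported in $B(y,2\sqrt R\rho)\subset B(y,\gamma/100)$. Put
$$h_y=\mu\varphi+\chi\psi_y .$$
On the cutoff annulus, $\|\nabla^2(\chi\psi_y)\|\le\operatorname{poly}(D)R^{(\kappa-1)/2}\le R^{-1/3}$. This gives (i). Part (ii) follows from Lemma 11 and the bounds on $\beta$.

For (iii), on the inner disc we add to $H'$ a matrix with $\Phi\ge0$. On the annulus, $\Phi$ drops by at most $(K+1)R^{-1/3}$, which is less than the margin in (8). Elsewhere we add nothing. ∎

### 6.4 The induction

We construct $C^1$ functions $F_0=f_0,F_1,F_2,\dots$, with $F_k-F_{k-1}$ supported in $Z_k$. Off $Y_1\cup\dots\cup Y_k$, the function $F_k$ is $C^3$ and its Hessian $H_k$ is positive definite. Statements about $H_k$ are understood off these finitely many points.

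Put $\lambda_y=\|H_{k-1}(y)\|$ for $y\in Y_k$. Before step $k$ we need two properties:
$$\Phi(H_{k-1})\ge0\quad\text{on }\textstyle\bigcup_{l\ge k}Z_l,\tag{9}$$
$$\|H_{k-1}-H_{k-1}(y)\|\le\lambda_y/Q\quad\text{on }B(y,10Q\rho_k),\ \text{ for each }y\in Y_k.\tag{10}$$
Both are trivial for $k=1$. They imply $\frac{\lambda_y}{2K}I\le H_{k-1}\le2\lambda_yI$ on the disc in (10).

Apply Lemma 13 with $H=H_{k-1}$ at each $y\in Y_k$, and put
$$F_k=F_{k-1}+\frac1D\sum_{y\in Y_k}h_y,\qquad\Psi_k=\frac1D\sum_{y\in Y_k}\lambda_y\mathbf 1_{B(y,\sqrt R\rho_k)}\nabla^2\psi_y\ \ge0 .$$
By (i),
$$\tfrac12H_{k-1}+\Psi_k\ \le\ H_k\ \le\ \tfrac32H_{k-1}+\Psi_k.\tag{11}$$
In particular $\lambda_y\omega_y\le\operatorname{poly}(D)\|H_k\|$ on $B(y,R\rho_k)$. For $x\in Z_k$, (ii) and (11) therefore give
$$\|\nabla^3(F_k-F_{k-1})(x)\|\le\frac{\operatorname{poly}(R)\|H_k(x)\|}{\operatorname{dist}(x,Y_k)},\qquad\|H_k(x)\|\le\frac{\operatorname{poly}(R)\rho_k\|H_{k-1}(x)\|}{\operatorname{dist}(x,Y_k)}.\tag{12}$$

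*Property (9) persists.* The matrix $H_k$ is a convex combination of $H_{k-1}$ and the matrices $H_{k-1}+\nabla^2h_y$. On later zones, all of these have $\Phi\ge0$, by (9), (iii) and Lemma 12(c).

*Property (10) follows from the earlier steps.* Let $y\in Y_k$ and $x\in B(y,10Q\rho_k)$. By Lemma 12(a), this disc contains no earlier site. Let $j_1<\dots<j_r$ be the indices $j<k$ with $x\in Z_j$, and put $j_{r+1}=k$. Lemma 12(b) and (11) give
$$\operatorname{dist}(x,Y_{j_i})\ge\tfrac12\Gamma\rho_{j_{i+1}}\ge\tfrac12\Gamma4^{r-i}\rho_k,\qquad\|H_{j_i}(x)\|\le2^{r-i}\|H_{k-1}(x)\|.$$
Summing the first estimate of (12) over $i$ gives
$$\|\nabla^3F_{k-1}(x)\|\le\frac{\operatorname{poly}(R)}{\Gamma\rho_k}\|H_{k-1}(x)\|.$$
Gronwall's inequality along segments from $y$ proves (10), since $Q\ll\Gamma$.

This completes the induction. Let $F$ be the last function constructed.

*The effect of later steps.* For $x\in Z_k$, put $a_k(x)=\rho_k\|H_{k-1}(x)\|$. Suppose $j<k$ are consecutive among the indices whose zones contain $x$. Then $H_{k-1}(x)=H_j(x)$, so (12) and Lemma 12(b) give $a_k(x)\le\operatorname{poly}(R)a_j(x)/\Gamma$. Summing the gradient bounds in (ii) as a geometric series, we get for $x\in Z_k$
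$$|\nabla(F-F_{k-1})(x)|\le\operatorname{poly}(R)\,a_k(x),\qquad|\nabla(F-F_k)(x)|\le\operatorname{poly}(R)\,a_k(x)/\Gamma.\tag{13}$$

### 6.5 The function $F$ satisfies (1)

We prove (1) with a constant $\operatorname{poly}(D)$ in place of $M$. Its exponent does not depend on $M,P,R,Q,\Gamma$, so the choice of $M$ is not circular.

For $t>0$, let $F^t$ be the function obtained after all steps with $\rho_k\ge t/Q$, and let $H^t$ be its Hessian. Put
$$w(a,t)=\inf_{B(a,2t)}\lambda_{\min}(H^t).$$

**Claim 1.** $m_{F^t}(a,t)\le\operatorname{poly}(D)\,t\,w(a,t)$.

Let $B=B(a,2t)$. Let $k$ be the last index with $\rho_k\ge t/Q$ whose zone meets $B$. If there is none, then $H^t=I$ on $B$, and we put $\omega=1$.

Otherwise $F^t=F_k$ on $B$. Let $Y$ be the set of $y\in Y_k$ for which $B(y,R\rho_k)$ meets $B$. Each $y\in Y$ has $B\subseteq B(y,10Q\rho_k)$. By (10), the numbers $\lambda_y$ with $y\in Y$ are within a factor 2 of a common value $\lambda$. Put $\omega=\lambda\bigl(1+\sum_{y\in Y}\omega_y\bigr)$. By (10) and (11), in both cases,
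$$\frac{\omega}{\operatorname{poly}(D)}\,I\le H^t\le\operatorname{poly}(D)\,\omega I\quad\text{on }B.\tag{14}$$

The integral of $|x-y|^{\kappa-1}$ along a segment in $B$ is at most $O(t/\kappa)\inf_{x\in B}|x-y|^{\kappa-1}$. Indeed, if $\operatorname{dist}(y,B)\ge t$, the integrand varies by a factor of at most 5. Otherwise the integral is at most $2(5t)^\kappa/\kappa$, and the infimum is at least $(5t)^{\kappa-1}$. Integrating (14) proves the claim.

**Claim 2.** $|\nabla F-\nabla F^t|\le t\,w(a,t)/4$ on $B(a,t)$.

Let $x\in B(a,t)$. Let $l$ be the first index with $\rho_l<t/Q$ and $x\in Z_l$. If there is none, the difference vanishes at $x$. Otherwise (13) bounds it by $\operatorname{poly}(R)\rho_l\|H^t(x)\|$.

By Lemma 12(a), $|x-y|\ge Q\rho_l$ for all $y\in Y$. Hence, for $x'\in B$,
$$|x'-y|\le|x-y|+3t\le\frac{4t}{Q\rho_l}|x-y| .$$
So $\omega(x)\le\frac{4t}{Q\rho_l}\inf_B\omega$. By (14), the difference is at most $\operatorname{poly}(R)\,t\,w(a,t)/Q$. This proves the claim, since $R\ll Q$.

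**Claim 3.** If $t'\le t$, then $w(a,t')\ge\frac{t'}{2t}w(a,t)$.

By Lemma 12(b), a point lies in at most $1+\log_2(t/t')$ zones with $t'/Q\le\rho_k<t/Q$. By (11), each of these steps at worst halves the Hessian. This proves the claim.

Now let $a,b\in B(x,t)$ be distinct, and put $t'=|a-b|\le2t$. Claim 2 at scale $t'$ gives
$$\langle\nabla F(a)-\nabla F(b),a-b\rangle\ge\tfrac12t'^2w(a,t').$$
Claims 1–3 give
$$m_F(x,t)\le m_F(a,2t)\le\operatorname{poly}(D)\,t\,w(a,2t)\le\operatorname{poly}(D)\frac{t^2}{t'}w(a,t').$$
Together these prove (1) for $F$, since $D\ll M$.

### 6.6 The function $F$ satisfies (5)

Let $y\in Y_k$, and write $u=u_k$, $\rho=\rho_k$ and $\lambda=\lambda_y$. Then $\rho/\Gamma\le\sigma\le2\rho/\Gamma$. Let $t$ and $z\notin S_u$ satisfy (4), and put $x=y+tn$. Both $x$ and $z$ lie in $B(y,\sigma)\setminus S_u$.

Let $Y'=Y_k\cap B(y,\rho)$. By (10), $\lambda_{y'}\le2\lambda$ for every $y'\in Y_k$ whose modification reaches $B(y,\sigma)$. By (10) and (i), the function
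$$F_k-\frac1D\sum_{y'\in Y'}\lambda_{y'}\psi_{y'}$$
has Hessian of norm at most $\operatorname{poly}(D)\lambda$ on $B(y,\sigma)$.

For $y'\in Y'$, flatness shows that the normal at $y'$ differs from $n$ by $O(\varepsilon)\le\kappa$. It also shows that $x$ and $z$ lie in the sector of Lemma 11(c) at $y'$. Using (13) for the later steps, we obtain
$$\langle\nabla F(z)-\nabla F(x),n\rangle\ge\frac\rho D\sum_{y'\in Y'}\lambda_{y'}\left[\Bigl(\frac{|z-y'|}\rho\Bigr)^{\kappa}-\Bigl(\frac{|x-y'|}\rho\Bigr)^{\kappa}-O(\kappa)\right]-\frac{\operatorname{poly}(R)\lambda\rho}\Gamma .$$

By (4), $|x-y'|\le2|z-y|+|z-y'|\le5|z-y'|$. So every bracket is at least $-O(\kappa)$. For $y'=y$, the difference of the two powers is at least
$$(t/\rho)^\kappa\bigl(e^{\kappa D^2}-1\bigr)\ge e^{-1}\Gamma^{-\kappa}\kappa D^2\ge\kappa D^2/3 .$$
There are at most $D$ terms. Hence
$$\langle\nabla F(z)-\nabla F(x),n\rangle\ge\kappa\lambda\rho\,(D/3-O(1))\ge\kappa\lambda\rho .$$

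On the other hand, (10) and (13) give $m_F(y,\rho)\le\operatorname{poly}(R)\lambda\rho$. Since $s\le2\Gamma^2\rho$, inequality (2) for $F$ gives
$$\delta\,m_F(y,s)\le\Gamma^{-5}\cdot\operatorname{poly}(R)\Gamma^4\lambda\rho\le\kappa\lambda\rho .$$
This proves (5).

Finally, (1) and (5) are preserved when we add an affine function to $F$ or multiply it by a positive constant. As $F$ is strictly convex, we can normalize it to lie in $\mathcal K$. This proves Proposition 9. ∎

## 7. Proof of the Theorem

**Triangulating.** In each face of $G$, choose one vertex from each boundary component and join the chosen vertices by a path. The result is simple and connected, with maximum degree at most $3\Delta$.

In each face of this graph, with boundary walk $v_1\dots v_k$, insert a new cycle $a_1b_1\dots a_kb_k$. Join $a_i$ to $v_i$, and join $b_i$ to $v_i$ and $v_{i+1}$. Triangulate the remaining $2k$-gon by a zigzag. Choose as outer face a triangle lying in the outer face of $G$.

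This gives a simple plane triangulation $T\supseteq G$ of maximum degree at most $12\Delta$. So we may take $D=O(\Delta)$.

**A balanced drawing.** Put $\Lambda=\Gamma^7$. Lemma 4 and Propositions 9 and 10 give a packing of $T$ with $r_u\le\Lambda r_v$ for all adjacent $u,v$. By Lemmas 2 and 5(b), its drawing satisfies, for each face $uvw$,
$$|p_u-p_v|\le r_u+r_v,\qquad\operatorname{dist}(p_w,p_up_v)\ge\frac{r_w}{12M}.\tag{15}$$

**Rounding.** We round as in [6]. Let $q_v$ be the integer power of 2 with
$$\frac{r_v}{200M\Lambda}<q_v\le\frac{r_v}{100M\Lambda}.$$
Move each $p_v$ linearly to a nearest point of $q_v\mathbb Z^2$.

In a face $uvw$, all three vertices move by less than $r_w/(100M)$. By (15), no face degenerates during the motion, including the outer triangle. A piecewise affine map of a triangulated disc is injective if it preserves the orientation of every triangle and maps the boundary homeomorphically onto the boundary of a triangle. So the result is a plane drawing of $T$ with the same embedding.

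Consider an edge $uv$ with $q_v\le q_u$. Its vector now lies in $q_v\mathbb Z^2$ and has length at most $4\Lambda r_v\le800M\Lambda^2q_v$. So it is parallel to an integer vector of length at most $800M\Lambda^2$. Moreover, every edge at any vertex $v$ has length between $r_v/(24M)$ and $4\Lambda r_v$.

Since $M$ and $\Lambda$ are fixed powers of $D=O(\Delta)$, deleting the added vertices and edges gives the required drawing of $G$. ∎
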